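\documentclass{article}
\title{Ekedahl--Oort types of smooth curves in large characteristic, with applications to $a$-numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Fl}{\mathbf{F}}
\newcommand{\Sp}{\mathrm{Sp}}
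\newcommand{\LG}{\mathrm{LG}}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}
\maketitle

\begin{abstract}
The $p$-torsion of a principally polarized abelian variety of dimension $g$ in characteristic $p$ has one of $2^g$ Ekedahl--Oort types. We prove that if $p$ is large in terms of $g$, then every type of codimension less than $3g-3$ occurs for the Jacobian of a smooth curve. In particular, there are smooth curves of genus $g$, $p$-rank $f$ and $a$-number $a$ whenever $1\le a\le g-f$ and $\binom{a}{2}\le 2g+f-4$.

We use nothing about curves except their monodromy. Every $d$-dimensional family of abelian varieties with maximal variation and Zariski dense monodromy contains, modulo every large prime, all the types of codimension less than $d$. This applies to hyperelliptic curves and to plane curves.
\end{abstract}

\section{Introduction}
An elliptic curve in characteristic $p$ is either ordinary or supersingular. For odd $p$, the curve $y^2=x(x-1)(x-\lambda)$ is supersingular exactly when the coefficient of $x^{p-1}$ in
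\[
\big(x(x-1)(x-\lambda)\big)^{(p-1)/2}
\]
vanishes. This coefficient is a polynomial in $\lambda$ of degree $(p-1)/2$. Igusa \cite{igusa} observed that it satisfies the Picard--Fuchs equation of the family, and deduced that its roots are simple. Thus the number of supersingular curves grows with $p$.

In genus $g$ the two possibilities are replaced by $2^g$, and it is a long-standing problem to decide which of them occur for smooth curves. We refer the reader to \cite{pries2009} and to Pries's survey \cite{pries2025}.

\subsection{Ekedahl--Oort types}
Let $\Ag$ be the moduli space of principally polarized abelian varieties of dimension $g$. Over $\Fb$, the group scheme $A[p]$ of such a variety is classified by a sequence $\nu=(\nu_1,\ldots,\nu_g)$ with $\nu_i-\nu_{i-1}\in\{0,1\}$, where $\nu_0=0$. This is the \emph{Ekedahl--Oort type} of $A$. The varieties of type $\nu$ form a stratum $S_\nu\subset\Ag$ of codimension
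\[
c(\nu)=\sum_{i=1}^{g}(i-\nu_i),
\]
see Oort \cite{oort}. The $p$-rank of $A$ is $f=\max\{i:\nu_i=i\}$, and its $a$-number is $a=g-\nu_g$. Some types are listed in the following table.
\begin{center}
\begin{tabular}{||c c c||}
\hline
$\nu$ & $c(\nu)$ & Description \\ [0.5ex]
\hline\hline
$(1,2,\ldots,g)$ & $0$ & ordinary \\
$(0,1,\ldots,g-1)$ & $g$ & general of $p$-rank $0$ \\
$(1,\ldots,f,f,f+1,\ldots,g-a,\ldots,g-a)$ & $g-f+\binom{a}{2}$ & general of $p$-rank $f$ and $a$-number $a\ge1$ \\
$(0,\ldots,0)$ & $g(g+1)/2$ & superspecial \\ [1ex]
\hline
\end{tabular}
\end{center}
Curves of genus $g\ge2$ depend on $3g-3$ parameters. One therefore expects a family of smooth curves of type $\nu$ whenever $c(\nu)<3g-3$. The difficulty is that the intersection of $S_\nu$ with the closure of the locus of Jacobians might consist entirely of Jacobians of singular curves, or be empty.

\subsection{Main results}
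We confirm this expectation for all but finitely many primes.
\begin{thm}\label{thm:curves}
Let $g\ge2$, and let $p$ be a prime which is sufficiently large in terms of $g$. Every type $\nu$ with $c(\nu)<3g-3$ is the type of the Jacobian of a smooth curve of genus $g$ over $\Fb$. The locus of such curves has a component of dimension $3g-3-c(\nu)$.
\end{thm}
This is a special case of a statement about arbitrary families.
\begin{definition}
Let $M$ be a smooth irreducible variety over $\Qb$ of dimension $d\ge1$, carrying a principally polarized abelian scheme of relative dimension $g$. We say that $M$ is a \emph{big family} if the map $M\to\Ag$ is generically finite onto its image, and the monodromy group acting on $H^1$ is Zariski dense in $\Sp_{2g}$.
\end{definition}
We spread out all our data over a ring of $S$-integers. A subscript $p$ denotes the fibre over $\Fb$ at any prime above $p$.
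\begin{thm}\label{thm:main}
Let $M$ be a big family of dimension $d$. There is a dense open subset $M^\circ\subset M$ such that the following hold for all sufficiently large $p$ and all types $\nu$.
\begin{enumerate}
\item If $c(\nu)\le d$, then some point of $M^\circ_p$ maps to the closure of $S_\nu$.
\item If $c(\nu)<d$, then the preimage of $S_\nu$ in $M^\circ_p$ is non-empty, of pure dimension $d-c(\nu)$.
\end{enumerate}
\end{thm}
The moduli space of curves with level $3$ structure is a big family, so Theorem~\ref{thm:curves} follows.
\begin{remark}
We give no explicit bound on $p$. In the borderline case $c(\nu)=d$ we reach only the closure of $S_\nu$, and we prove no existence result when $c(\nu)>d$. On the other hand, $M$ may be replaced by any dense open subset. For instance, if $g\ge3$ then the curves in Theorem~\ref{thm:curves} may be taken to have no non-trivial automorphisms.
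\end{remark}

\subsection{Previous work}
Curves with prescribed $p$-torsion have been constructed by various authors:
\begin{itemize}
\item Faber and van der Geer \cite{fvdg} proved that every $p$-rank occurs in every genus and every characteristic. Glass and Pries \cite{gp} proved the same for hyperelliptic curves when $p$ is odd.
\item Pries \cite{pries2009} realized, in every genus, the types of $a$-number $1$ and $p$-rank $g-2$ or $g-3$. For $p\ge5$ she also realized the type of $a$-number $2$ and $p$-rank $g-2$.
\item Zhou \cite{zhou} studied the strata in genus $4$, and Dragutinovi\'c \cite{drag} developed an inductive method based on stable curves.
\item Li, Mantovan, Pries and Tang \cite{lmpt} obtained further types from cyclic covers of the line, under congruence conditions on $p$.
\end{itemize}
In the opposite direction, Ekedahl \cite{ekedahl} and Re \cite{re} showed that the $a$-number cannot be close to $g$ when $g$ is large in terms of $p$. The cycle classes of the strata were computed by Ekedahl and van der Geer \cite{evdg}.

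The constructions above rely on degeneration or on automorphisms. Our proof is closer to Igusa's argument. We cut out $S_\nu$ in several steps. At each step the relevant functions have large degree and satisfy a fixed differential system, and the latter prevents their zeros from concentrating on the boundary.

The main external input is the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{bcfn}, in the form given by Bakker and Tsimerman \cite{bt}. Theorems of this kind were used to produce likely intersections in characteristic $0$ by Eterovi\'c and Scanlon \cite{es} and by Khelifa and Urbanik \cite{ku}. Urbanik \cite{urbanik} transferred them to large characteristic in order to bound unlikely intersections. We also use Stepanov's method of auxiliary polynomials \cite{stepanov}, and a \L ojasiewicz inequality in the spirit of Gabrielov \cite{gabrielov}.

\section{Further results}
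\subsection{\texorpdfstring{$p$}{p}-ranks and \texorpdfstring{$a$}{a}-numbers}
From Theorem~\ref{thm:curves} and the third row of the table we obtain
\begin{cor}
Let $g\ge2$, $f\ge0$ and $1\le a\le g-f$, and suppose that $\binom a2\le 2g+f-4$. For all sufficiently large $p$ there is a smooth curve over $\Fb$ of genus $g$, $p$-rank $f$ and $a$-number $a$.
\end{cor}
Taking $f=g-a$, we see that every $a$-number with $a(a+1)/2\le 3g-4$ occurs.

\subsection{Hyperelliptic curves and plane curves}
Hyperelliptic curves have Zariski dense monodromy by a theorem of A'Campo \cite{acampo}, and smooth plane curves by a theorem of Beauville \cite{beauville}. Theorem~\ref{thm:main} therefore gives
\begin{cor}\label{cor:hyper}
Let $p$ be sufficiently large in terms of $g\ge2$.
\begin{enumerate}
\item Every type with $c(\nu)\le 2g-2$ occurs for a smooth hyperelliptic curve of genus $g$.
\item If $g=\binom{n-1}{2}$ with $n\ge4$, then every type with $c(\nu)\le\binom{n+2}{2}-10$ occurs for a smooth plane curve of degree $n$.
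\end{enumerate}
\end{cor}
The first part has an elementary consequence. Given a squarefree $\varphi\in\Fb[x]$ of degree $2g+1$, write $\varphi^{(p-1)/2}=\sum_n \varphi_nx^n$. The $a$-number of $y^2=\varphi(x)$ is the corank of the matrix $(\varphi_{ip-j})_{1\le i,j\le g}$. Hence, for large $p$, this matrix attains every corank $a$ with $a(a+1)/2\le2g-2$.

Some primes have to be excluded. In characteristic $2$, all hyperelliptic curves of genus $g$ and $2$-rank $0$ have the same type \cite{ep}, so the conclusion of Corollary~\ref{cor:hyper}(1) fails there for $g\ge3$.

\section{Canonical flags and horizontal varieties}
\subsection{Review of canonical flags}
Let $A$ be a principally polarized abelian variety over $\Fb$. The space $H=H^1_{dR}(A)$ is symplectic, and $E=H^0(A,\Omega^1)$ is a Lagrangian subspace. The Frobenius $F\colon H\to H$ is $p$-linear, with kernel $E$ and Lagrangian image. By a \emph{flag} in $H$ we mean a chain of subspaces which contains $0$ and is stable under $U\mapsto U^\perp$. Set
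\[
\DD^0=\{0,H\},\qquad \DD^{n+1}=\{F(U),\,F(U)^\perp : U\in\DD^n\}.
\]
Each of these flags refines the previous one, and the sequence stabilizes at the \emph{canonical flag}.
\begin{thm}\label{thm:oort}\cite{oort}
The type $\nu$ determines, and is determined by, the numbers $\dim U$ and $\dim (U\cap E)$ for $U$ in the canonical flag. If $U_1\subset\cdots\subset U_{2g}$ is any complete flag refining the canonical flag, then $\nu_i=\dim F(U_i)$. The stratum $S_\nu$ has pure dimension $\sum\nu_i$, and its closure is a union of strata.
\end{thm}
Fix a type $\nu$, a symplectic space with a Lagrangian subspace $E$, and let $P\subset\Sp_{2g}$ be the stabilizer of $E$. Let $\Fl_n$ be the variety of flags whose members have the same dimensions as those of $\DD^n$ for type $\nu$. Let $O_n\subset\Fl_n$ be the $P$-orbit on which the numbers $\dim(U\cap E)$ are also the same. These varieties make sense in any characteristic. If $c_n$ is the codimension of $O_n$, then
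\begin{equation}\label{eq:cn}
0=c_0\le c_1\le c_2\le\cdots,\qquad c_n=c(\nu)\ \text{ for large } n.
\end{equation}
Indeed, $c_n$ is also the codimension of the set of Lagrangians in the prescribed position with respect to a fixed flag. For large $n$, Theorem~\ref{thm:oort} shows that this set is the Schubert cell $\{\dim(E\cap U_i)=i-\nu_i\}$, of dimension $\sum\nu_i$.

We say that $A$ \emph{agrees with $\nu$ to order $n$} if $\DD^j\in O_j$ for all $j\le n$. In this case $\DD^{n+1}\in\Fl_{n+1}$.
\begin{lem}\label{lem:closure}
If $c_n=c(\nu)$ and $A$ agrees with $\nu$ to order $n$, then $A$ lies in the closure of $S_\nu$.
\end{lem}
\begin{proof}
Let $Z_j\subset\Ag$ be the reduced locus of agreement to order $j$. On $Z_j$ the members of $\DD^{j+1}$ are subbundles. Locally, they define a morphism from $Z_j$ to a fibre of $\Fl_{j+1}\to\Fl_j$, and $Z_{j+1}$ is the preimage of a subvariety of codimension $c_{j+1}-c_j$. So every component of $Z_n$ has codimension at most $c_n$.

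Now let $S_{\nu'}\subset Z_n$ be a stratum of codimension at most $c_n$. By \eqref{eq:cn}, for both $\nu$ and $\nu'$ and for all $j\ge n$, the orbit $O_{j+1}$ is dense in the preimage of $O_j$. By induction the two types have the same orbits, so $\nu'=\nu$. Hence $S_\nu$ is dense in $Z_n$.
\end{proof}

\subsection{Transversality}
Let $M$ be a big family. We now write $E\subset H$ for the Hodge bundle and the de Rham bundle on $M$. After shrinking $M$, we assume that it is affine, that $M\to\Ag$ is quasi-finite, and that $H$ has a symplectic basis whose first $g$ vectors span $E$.

For any flag variety $\Fl$ of $\Sp_{2g}$, the Gauss--Manin connection defines a foliation of rank $d$ on $M\times\Fl$, and likewise on the bundle $M\times\Sp_{2g}$ of symplectic frames. We need the following case of the Ax--Schanuel theorem.
\begin{thm}\label{thm:as}\cite[Thm.~A]{bcfn}, \cite[Thm.~1.1]{bt}
Let $W\subset M_{\CC}\times\Sp_{2g}$ be an algebraic subvariety, and let $N$ be a component of its intersection with a leaf. If $\dim W-\dim N<\dim\Sp_{2g}$, then the monodromy on the Zariski closure of the image of $N$ in $M_{\CC}$ is not Zariski dense in $\Sp_{2g}$.
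\end{thm}
\begin{lem}\label{lem:trans}
Let $V\subset M\times\Fl$ be an irreducible subvariety of codimension $c$ which dominates $M$. At a general point of $V$, the tangent spaces to $V$ and to the leaf meet in dimension $\max(d-c,0)$.
\end{lem}
\begin{proof}
Suppose that the generic dimension is $i>\max(d-c,0)$. Choose a complex point in the open subset where $V$ is smooth and the dimension is $i$, lying over a Hodge generic point $x\in M(\CC)$. By the constant rank theorem, the leaf through this point meets $V$ locally in a manifold of dimension $i$.

The preimage of $V$ in the frame bundle has dimension $d-c+\dim\Sp_{2g}$. So Theorem~\ref{thm:as} gives a subvariety $Z\ni x$ of positive dimension whose monodromy is not Zariski dense. By Andr\'e's theorem \cite[Thm.~1]{andre}, the connected algebraic monodromy group of $Z$ is normal in the derived generic Mumford--Tate group of $Z$. The latter is $\Sp_{2g}$, since $x\in Z$. Hence the monodromy of $Z$ is finite, and the family is isotrivial on $Z$. This contradicts the quasi-finiteness of $M\to\Ag$.
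\end{proof}
Call a subvariety of $(M\times\Fl)_p$ \emph{horizontal} if it is tangent to the foliation at its general points.
\begin{cor}\label{cor:dim}
Let $V\subset M\times\Fl$ be locally closed, of codimension at least $c$. There is a dense open $M^\circ\subset M$ such that, for large $p$, every horizontal subvariety of $V_p$ lying over $M_p^\circ$ has dimension at most $\max(d-c,0)$.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:trans} and Noetherian induction, the part of $V$ over a suitable $M^\circ$ is a finite union of smooth varieties whose tangent spaces meet the foliation everywhere in dimension at most $\max(d-c,0)$. This remains true modulo large primes. The general point of an irreducible horizontal subvariety lies in one of the pieces.
\end{proof}

\subsection{Positivity}\label{sec:positivity}
Pass to a finite \'etale cover of $M$ with a level $3$ structure. Choose a normal projective compactification $\overline M$ which maps to a smooth toroidal compactification of the moduli space. Then $E\subset H$ extend to bundles $\overline E\subset\overline H$ on $\overline M$ with $\overline H/\overline E=\overline E^\vee$ \cite[Ch.~VI]{fc}. In characteristic $p>3$,
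\begin{equation}\label{eq:boundary}
F\ \text{ identifies }\ \Fr^*(\overline H/\overline E)\ \text{ with a subbundle of }\ \overline H\ \text{ on all of }\ \overline M_p,
\end{equation}
see \cite[\S5]{evdg}, or \cite{gk} for Shimura varieties of Hodge type.

Let $\LG$ be the Lagrangian Grassmannian, with tautological subbundle $\mathcal S$. Every cycle class on $\LG$ is a polynomial in the Chern classes of $\mathcal S^\vee$.
\begin{lem}\label{lem:positive}
Let $\Omega\subset\LG$ be a Schubert variety of codimension $d$, with class $Q(\mathcal S^\vee)$. Then $Q(\overline E)$ has positive degree on $\overline M$.
\end{lem}
\begin{proof}
Embed the Siegel space in $\LG(\CC)$, and let $o$ be its base point, with stabilizer $\mathrm U(g)$. Let $\omega$ be the value of $Q$ on the Chern forms of $\mathcal S^\vee$, taken for the metric invariant under the compact group $\mathrm{USp}(2g)$. An invariant form on a compact symmetric space is determined by its class. So $\omega$ is the average over $k\in\mathrm{USp}(2g)$ of the currents of integration on $k\Omega^\circ$, where $\Omega^\circ$ is the open cell.

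Consequently $\omega$ is non-negative on every complex $d$-plane $T\subset T_o\LG$, and is positive if $T$ is transverse to some $k\Omega^\circ$ passing through $o$. Here we may allow $k\in\Sp_{2g}(\CC)$. Indeed, the complex stabilizer of $o$ acts on $T_o\LG$ through $\mathrm{GL}_g(\CC)$, in which $\mathrm U(g)$ is Zariski dense.

At $o$, the curvature of the Hodge metric on $E$ is the negative of the curvature of $\mathcal S$. So the value of $Q$ on the Chern forms of $E$ is $\omega$ at $o$. By homogeneity, its pullback to $M$ is non-negative, and is positive wherever the period map meets a translate of $\Omega^\circ$ transversally. Such a point exists: apply Lemma~\ref{lem:trans} to the variety of pairs consisting of $x\in M$ and a complete flag with respect to which $E_x$ lies in $\Omega^\circ$. Finally, the integral of this form over $M$ is the degree of $Q(\overline E)$, by \cite{mumford} and \cite[Thm.~5.20]{kollar}.
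\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The theorem rests on the following proposition, which is proved in the next section.
\begin{proposition}\label{prop:key}
Let $M$ be a big family of dimension $d=c(\nu)$, and let $m$ be the least integer with $c_m=d$. For large $p$, some point of $M_p$ agrees with $\nu$ to order $m$.
\end{proposition}
Frobenius is horizontal. So on a smooth subvariety of $M_p$ of constant type $\nu$, the canonical flag is horizontal and lies in an orbit of codimension $c(\nu)$. By Corollary~\ref{cor:dim}, we can choose $M^\circ$ so that for large $p$ and all $\nu$,
\begin{equation}\label{eq:upper}
\text{the preimage of $S_\nu$ in $M_p^\circ$ has dimension at most }\max(d-c(\nu),0).
\end{equation}
Put $c=c(\nu)$. Part (1) is trivial if $c=0$. If $1\le c\le d$, a general linear section of $M^\circ$ of dimension $c$ is a big family, by the Lefschetz theorem for fundamental groups. Part (1) follows by applying Proposition~\ref{prop:key} to this section and using Lemma~\ref{lem:closure}.

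Suppose $c<d$. The preimage of the closure of $S_\nu$ is non-empty by (1), and its components have dimension at least $d-c$ since $\Ag$ is a smooth stack. The other strata in this closure have larger codimension, so by \eqref{eq:upper} their preimages have dimension less than $d-c$. Together with \eqref{eq:upper} for $\nu$, this proves (2). \qed

\section{Proof of Proposition~\ref{prop:key}}
Put $r_n=d-c_n$ and $N_n=r_0+\cdots+r_{n-1}$, so that $r_n\ge1$ for $n<m$ and $r_m=0$. An object is called \emph{fixed} if it is chosen in characteristic $0$. Finitely many such objects will be chosen, and $p$ is large in terms of all of them. Implied constants never depend on $p$.

\subsection{A tower of horizontal varieties}\label{sec:tower}
\emph{Test sets.} Let $B\subset P$ be the standard Borel subgroup. The dense $B$-orbit $O_n^B\subset O_n$ contains a flag $o_n$ of coordinate subspaces, and there is a morphism $u_n\colon O_n^B\to B$ with $u_n(U)\,o_n=U$. Let $\Phi_n$ be the fibre of $\Fl_{n+1}\to\Fl_n$ over $o_n$. Using $u_n$, we identify the preimage of $O_n^B$ in $\Fl_{n+1}$ with $O_n^B\times\Phi_n$. Note that $\Phi_0=\LG$.

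For $n\ge1$, taking images in $H/E$ gives a map
\[
j_n\colon\Phi_{n-1}\cap O_n\to\Psi_n.
\]
Here $\Psi_n$ is the variety of chains in $H/E$, of the appropriate dimensions, which refine the image of $o_{n-1}$. The stabilizer of $o_{n-1}$ in $P$ is transitive on the source. It is also transitive on the target, since it contains the general linear groups of the steps of the image of $o_{n-1}$. So $j_n$ is surjective with equidimensional fibres. Moreover, $F(U)$ has the same dimension as the image of $U$ in $H/E$. Therefore a permutation of coordinates identifies $\Psi_n$ with $\Phi_n$, once we remember only the isotropic members of a flag.

A \emph{test set} at level $n<m$ is a set $V^\circ=j_{n+1}^{-1}(\Omega)$, where $\Omega\subset\Psi_{n+1}$ is a Schubert variety of codimension $r_{n+1}$. It is non-empty and has pure codimension $(c_{n+1}-c_n)+r_{n+1}=r_n$ in $\Phi_n$. We write $V$ for its closure. There are finitely many test sets.

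\medskip\noindent
\emph{The fixed data.} We successively choose affine dense open sets $X_n\subset M\times O_n^B$ for $0\le n<m$. Each comes with functions $t_1,\ldots,t_{r_n}$ and commuting vector fields $\partial_1,\ldots,\partial_{r_n}$ dual to them, which span the intersection of $TX_n$ with the foliation. For $n=0$ these are given by \'etale coordinates on an open subset of $M$.

Let $R_n$ be the tensor product of $\mathcal O(X_n)$ with the homogeneous coordinate ring of $\Phi_n$ in the Pl\"ucker embedding. The Gauss--Manin connection lifts the $\partial_i$ to commuting derivations $\nabla_i$ of $R_n$ which preserve degrees. Suppose $n+1<m$. By Lemma~\ref{lem:trans} there is an affine open set $W=\{q\neq0\}\subset X_n\times\Phi_n$, with $q\in R_n$ homogeneous of positive degree, having the following properties. It meets $M\times O_{n+1}$ in a non-empty subset $X_{n+1}$ of $M\times O^B_{n+1}$. This subset is cut out by a tuple $\eta$ of $r_n-r_{n+1}$ functions. For some tuple $t'$ of $r_{n+1}$ further functions, the matrix of $\nabla$-derivatives of $(\eta,t')$ is invertible on $W$. We take $t'$ as the functions attached to $X_{n+1}$.

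Before passing from $X_n$ to $X_{n+1}$, we shrink $X_n$ to arrange the following.
\begin{itemize}
\item[$(*)$] For each test set at level $n$ there is a chain of homogeneous ideals $I_0\subset\cdots\subset I_l$ in $R_n$. The ideal $I_0$ defines $X_n\times V$, the ideal $I_l$ defines the empty set, and $I_{k+1}=I_k+(J)$, where $J=\det(\nabla_iG_j)$ for some forms $G_1,\ldots,G_{r_n}\in\sqrt{I_k}$.
\end{itemize}
It is enough to construct the chain over the function field of $X_n$. Each component of the zero set of $I_k$ has codimension at least $c_n+r_n=d$ in $M\times\Fl_{n+1}$. By Lemma~\ref{lem:trans}, its general tangent space meets the foliation trivially. So the $G_j$ can be chosen with $J$ non-zero on a given component, and the process stops by Noetherian induction.

We replace $M$ by $X_0$, chosen so that $\overline M\setminus M$ is a hyperplane section in a projective embedding of $\overline M$. This gives affine coordinates $z$ on $X_0$. We fix affine coordinates $z$ on each $X_n$ which include those of $X_{n-1}$.

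\medskip\noindent
\emph{Characteristic $p$.} Let $Y_n\subset(X_n)_p$ be the set of points $(x,\DD^n(x))$ for which $x$ agrees with $\nu$ to order $n$. We do not yet know that it is non-empty. Define
\[
f_n=u_n^{-1}\DD^{n+1}\colon Y_n\to\Phi_n,\qquad \psi_n=j_n\circ f_{n-1}\colon Y_n\to\Psi_n\quad(n\ge1).
\]
Let $\Lambda$ be the $2g\times g$ matrix of $F\colon H/E\to H$. Its columns are horizontal, and by \eqref{eq:boundary} its entries are polynomials in $z$ of degree $O(p)$. Write $\bar u_n$ for the action of $u_n$ on $H/E$, and use the exponent $(p)$ for entrywise $p$th powers. The isotropic members of $f_n$ are spanned by fixed sets of columns of
\begin{equation}\label{eq:frame}
u_n^{-1}\Lambda\,\bar u_n^{(p)}.
\end{equation}
Let $e$ be the Pl\"ucker vector of $f_n$ formed from these columns. It is nowhere zero, and its entries have degree $O(p)$ in $z$. Since $p$th powers have derivative zero, $\Lambda\bar u_n^{(p)}$ is horizontal.

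It follows by induction that $Y_n$ is closed in $(X_n)_p$, smooth and horizontal, with \'etale coordinates $t_1,\ldots,t_{r_n}$. Indeed, the graph of $f_n$ is then horizontal, and $Y_{n+1}$ is its transverse intersection with $\{\eta=0\}$ inside $W$. On $Y_n$ we have
\begin{equation}\label{eq:ode}
\partial_i\big(Q(e)\big)=(\nabla_iQ)(e)\qquad\text{for all }Q\in R_n.
\end{equation}

We embed $Y_n$ in affine space by the coordinates $z$ of $X_n$, together with the $p$th powers of the coordinates of $X_{n-1}$ if $n\ge1$. Its degree $\delta_n$ satisfies
\begin{equation}\label{eq:degree}
\delta_n=O(p^{N_n}).
\end{equation}
This follows from B\'ezout's theorem. The graph of $(f_n,z^{(p)})$ over $Y_n$ has degree $O(p^{r_n}\delta_n)$, and $Y_{n+1}$ is obtained from it by intersecting with a fixed variety and applying a fixed change of coordinates.

\subsection{Auxiliary results}
In this subsection $n<m$ and $r=r_n$. Let $K=\Fb((s))$, with valuation $v$, and let $\TT=\Fb[[s,\tau_1,\ldots,\tau_r]]$. The valuation of a vector is the least valuation of an entry. A vector or matrix over $\TT[1/s]$ \emph{has poles at most $a$} if its entries lie in $s^{-a}\TT$. We begin with a form of Hensel's lemma.
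\begin{lem}\label{lem:hensel}
Let $G\in\TT[1/s]^r$, with Jacobian matrix $G'$ at $\tau=0$. Suppose that $G$ and $(G')^{-1}$ have poles at most $a\ge0$. Then $G(s^{2a}\theta)=G(0)+s^{3a}\tau$ for some $\theta\in(\tau)\TT^r$. In particular, if $v(G(0))>3a$ then $G$ has a zero of valuation at least $v(G(0))-a$.
\end{lem}
\begin{proof}
After multiplication by $s^{-2a}(G')^{-1}$, the equation reads $\theta+(\text{higher terms in }\theta)=s^a(G')^{-1}\tau$. All its coefficients are integral, so it can be solved recursively. For the last claim take $\tau=-s^{-3a}G(0)$.
\end{proof}
For $y\in Y_n(K)$, let $b=b(y)\ge0$ be the largest order of a pole of an affine coordinate of $y$.
\begin{lem}\label{lem:disc}
For every $y\in Y_n(K)$ there is a point $\xi\in Y_n(\TT[1/s])$ such that
\begin{enumerate}
\item $z(\xi)-z(y)$ has entries in $(\tau)\TT$, and $t(\xi)=t(y)+s^\rho\tau$ with $0\le\rho=O(b)$;
\item the vector $\hat e=s^{-v(e(y))}e(\xi)$ has poles $O(b)$.
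\end{enumerate}
\end{lem}
\begin{proof}
We may replace $\tau$ by $s^{O(b)}\tau$ at any stage, and we call this shrinking.

We first prove (1) for $n=0$. As $t$ is \'etale, Taylor's formula for $t$ and for the equations of $M$ expresses $z-z(y)$ as a linear function of $t-t(y)$ plus terms of degree at least $2$ in $z-z(y)$. The coefficients are values at $y$ of fixed regular functions, so they have poles at most $a=O(b)$. Substituting $z-z(y)=s^aw$ and $t-t(y)=s^{2a}\tau$ gives a recursion for $w$ with integral coefficients.

Next we deduce (2) from (1). By (1), the projection of $\xi$ to $M$ extends to a morphism from $\operatorname{Spec}\TT$ to $\overline M$, under which the hyperplane at infinity pulls back to a divisor of $s^b$. Choose a basis of the pullback of $\overline H/\overline E$. By \eqref{eq:boundary},
\begin{equation}\label{eq:factor}
\Lambda(\xi)=\Lambda'\gamma_0^{(p)},
\end{equation}
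where $\gamma_0$, $\gamma_0^{-1}$, $\Lambda'$ and a left inverse of $\Lambda'$ have poles $O(b_0)$. Here $b_0\le b$ is the pole order of the coordinates of $X_0$. Let $w$ be the wedge product of a set of columns of $\gamma_0\bar u_n$. It has poles $O(b)$, and $v(w(0))=O(b)$. After shrinking, $s^{-v(w(0))}w$ is therefore integral. The corresponding wedge product of columns of \eqref{eq:frame} is the image of $w^{(p)}$ under an exterior power of $u_n^{-1}\Lambda'$. This matrix and a left inverse of it have poles $O(b)$, which gives (2).

Finally, assume both claims at level $n$, and let $y\in Y_{n+1}(K)$. Take $\xi$ for the image of $y$ in $Y_n$. The regular functions on $W$ which were fixed have poles $O(b)$ at $y$, so $v(q(\hat e(0)))=O(b)$. By (2), after shrinking, $(\xi,f_n(\xi))$ is a point of $W$ whose coordinates differ from those of $y$ by elements of $(\tau)\TT$. Lemma~\ref{lem:hensel} applies to $G=(\eta,t')$ with $a=O(b)$. Reparametrize accordingly, and set the parameters corresponding to $\eta$ equal to zero. This proves (1) at level $n+1$.
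\end{proof}

Let $y\in Y_n(K)$ be non-constant. If $b(y)>0$, put $\beta(y)=b(y)$. Otherwise $y$ reduces to a point $y_0\in Y_n(\Fb)$, and we put $\beta(y)=v(z(y)-z(y_0))$. In both cases $1\le\beta(y)<\infty$. Although $f_n$ has degree of order $p$, its contact with a test set is bounded independently of $p$.
\begin{lem}\label{lem:loj}
Let $V$ be the closure of a test set at level $n$. For every non-constant $y\in Y_n(K)$, the ideal of $V$ has valuation $O(\beta(y))$ at $f_n(y)$.
\end{lem}
\begin{proof}
Take $\xi$ and $\hat e$ from Lemma~\ref{lem:disc}, and the chain from $(*)$. Let $v(I_k)$ be the least valuation at $(y,\hat e(0))$ of a fixed set of generators of $I_k$. We show that $v(I_k)=O(\beta)$ by descending induction. For $k=l$ this follows from the Nullstellensatz, as $v(\hat e(0))=0$.

Suppose that $v(I_{k+1})=O(\beta)$, while $v(I_k)>C\beta$ for a large constant $C$. Then $J(\hat e(0))$ has valuation $O(\beta)$, while the $G_j(\hat e(0))$ have valuation at least a large multiple of $\beta$. The series $G_j(\hat e)$ have poles $O(b)$. By \eqref{eq:ode}, their Jacobian determinant at $0$ is $s^{r\rho}J(\hat e(0))$. So Lemma~\ref{lem:hensel} applies with $a=O(\beta)$. If $C$ is large enough, it gives a point $y'\in Y_n(K)$ with
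\[
G_1(e(y'))=\cdots=G_r(e(y'))=0,\qquad J(e(y'))\ne0,\qquad v(z(y')-z(y))>\beta.
\]
By \eqref{eq:ode}, the first two conditions define a subscheme of $Y_n$ which is \'etale over $\Fb$. Hence $y'$ is constant. The third condition now forces $b(y)=0$ and $y'=y_0$, and then it contradicts the definition of $\beta$.
\end{proof}

For a fixed non-zero $\sigma\in\mathcal O(X_n)$, put $Y_n(\sigma)=Y_n\cap\{\sigma\neq0\}$. We compute intersection numbers on normal projective models $\overline Y$ of $Y_n(\sigma)$ which dominate its projective closure, and on which the maps under discussion are morphisms. Let $h$ be the pullback of the hyperplane at infinity, so that $h^r\le\delta_n$. If $\alpha$ is a class of codimension $r$ on $\Phi_n$, we write $\langle f_n,\alpha\rangle_\sigma$ for the degree of $f_n^*\alpha$ on $\overline Y$, and similarly for $\psi_n$.

We use two standard facts. An effective divisor has non-negative intersection with a product of nef divisors. On a flag variety with Pl\"ucker class $L$, any fixed class $\alpha$ of codimension $i$ has $CL^i\pm\alpha$ effective for some $C$, and effective cycles can be moved into general position. So in an intersection number with nef divisors, $\alpha$ may be bounded by $CL^i$. Note also that $O(p)h-f_n^*L$ is effective.

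\begin{lem}\label{lem:excess}
Let $V$ be the closure of a test set at level $n$. There is a constant $C$, independent of $\sigma$ and $p$, such that
\[
\langle f_n,V\rangle_\sigma\le C\cdot\#\{y\in Y_n(\sigma):f_n(y)\in V\}+O_\sigma(p^{r-1}\delta_n).
\]
The set on the right is finite.
\end{lem}
\begin{proof}
Let $A\ge1$ be an integer bounding the implied constant in Lemma~\ref{lem:loj}. That lemma shows that $f_n^{-1}(V)$ contains no curve. Choose $\overline Y$ containing $Y_n(\sigma)$, and put $k=\dim\Phi_n=\dim(\overline Y\times V)$. Let $\mathcal I$ be the pullback to $\overline Y\times V$ of the ideal of the diagonal of $\Phi_n$, and let $\EE$ be the exceptional divisor of its normalized blow-up. By \cite[Prop.~6.1 and Cor.~4.2.2]{fulton},
\begin{equation}\label{eq:excess}
\langle f_n,V\rangle_\sigma=\sum_{i=1}^{k}(-1)^{i-1}c_{k-i}(T_{\Phi_n})\cdot\EE^i,
\end{equation}
where the tangent bundle is pulled back from $V$.

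Each $y\in Y_n(\sigma)$ with $f_n(y)\in V$ gives an isolated zero of $\mathcal I$, with maximal ideal $\mathfrak m$ say. Its contribution to \eqref{eq:excess} is the multiplicity of $\mathcal I$. By Lemma~\ref{lem:loj}, $v(\mathcal I)\le Av(\mathfrak m)$ on every arc through this point. So $\mathfrak m^A$ is integral over $\mathcal I$. As $Y_n$ is smooth, the multiplicity is at most $C=A^k\deg V$.

Let $\EE'$ be the rest of $\EE$. Regard $\sigma$ as a section of a fixed multiple of $h$, with zero divisor $\Sigma$. Applying Lemma~\ref{lem:loj} to a general arc transverse to a component of $\EE'$, we find that $\EE'\le A(h+\Sigma)$. Indeed, on such an arc either $\beta=b$, or $\sigma(y_0)=0$ and $\beta\le v(\sigma(y))$.

Put $\LL=f_n^*L+L|_V$. Both $\LL$ and $\LL-\EE$ are base point free. Writing $\EE=\LL-(\LL-\EE)$, we bound the absolute value of the contribution of $\EE'$ to \eqref{eq:excess} by
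\[
O\Big(\sum_{i=0}^{k-1}\EE'\cdot\LL^{k-1-i}(\LL-\EE)^i\Big)=O_\sigma\big(h\cdot\LL^{k-1}\big)=O_\sigma\big(h\cdot(f_n^*L)^{r-1}\big)=O_\sigma(p^{r-1}\delta_n).\qedhere
\]
\end{proof}

The next lemma shows that few of these points lie on the boundary of the test set.
\begin{lem}\label{lem:stepanov}
Let $V^\circ$ be a test set at level $n$, and let $\varepsilon>0$. There is a fixed non-zero $\sigma$ such that, for large $p$,
\[
\#\{y\in Y_n(\sigma):f_n(y)\in V\setminus V^\circ\}\le\varepsilon p^r\delta_n.
\]
\end{lem}
\begin{proof}
Put $\kappa=\deg\Phi_n$ and $T=(\kappa+\ell)D$, where $\ell$ is a large integer and $D$ is large in terms of $\ell$. We look for a non-zero $Q\in R_n$ of degree $D$ such that $\nabla^\alpha Q$ vanishes on $X_n\times(V\setminus V^\circ)$ for all $|\alpha|<T$.

We work over the function field of $X_n$. By the Leibniz rule, the conditions with $|\alpha|=i$ are linear on the space cut out by those with $|\alpha|<i$. The forms of degree $D$ have dimension of order $D^{\dim\Phi_n}$. As $V\setminus V^\circ$ has codimension at least $r+1$, there are $O(T^rD^{\dim\Phi_n-r-1})$ conditions. So $Q$ exists for large $D$, and we clear its denominators.

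Let $Z\subset X_n\times\Phi_n$ be the common zero set of the $\nabla^\alpha Q$ with $|\alpha|\le\kappa D$. Suppose that a component of $Z$ dominates $X_n$ and has codimension at most $r$. By Lemma~\ref{lem:trans}, the $\nabla_i$ span its normal space at a general point. Then $Q$ has multiplicity greater than $\kappa D$ along this component. This is impossible, as $Q$ cuts out a divisor of degree $\kappa D$ on a general fibre $\Phi_n$. Hence, by Corollary~\ref{cor:dim}, we can choose $\sigma$ so that the functions
\[
(\nabla^\alpha Q)(e),\qquad|\alpha|\le\kappa D,
\]
have finitely many common zeros on $Y_n(\sigma)$.

For large $p$ these functions are polynomials of degree at most $CpD$, with $C$ independent of $\ell$ and $D$. By \eqref{eq:ode}, and since $p>T$, they vanish to order at least $\ell D$ at each point that we are counting. Applying B\'ezout's theorem to $r$ general linear combinations of them, we see that there are at most $(Cp/\ell)^r\delta_n$ such points. We take $\ell$ with $(C/\ell)^r\le\varepsilon$.
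\end{proof}

It remains to compute the left-hand side of Lemma~\ref{lem:excess}.
\begin{lem}\label{lem:compare}
Let $\Omega\subset\Phi_n$ be a Schubert variety of codimension $r$.
\begin{enumerate}
\item If $n=0$, then $\langle f_0,\Omega\rangle_\sigma=c_\Omega\,p^d+O(p^{d-1})$ with $c_\Omega>0$.
\item If $n\ge1$, then $\langle f_n,\Omega\rangle_\sigma=p^r\langle\psi_n,\Omega\rangle_\sigma+O(p^{r-1}\delta_n)$, under the identification of $\Psi_n$ with $\Phi_n$.
\end{enumerate}
\end{lem}
\begin{proof}
The class of $\Omega$ is a polynomial in the Chern classes of the isotropic tautological subbundles. Let $\UU_i$ be their pullbacks under $f_n$. We compare them with bundles $\UU_i'$.

For $n=0$ let $\UU'=\Fr^*\overline E^\vee$. By \eqref{eq:boundary}, $\UU$ and $\UU'$ are the saturations of the image of $F$ in two fixed extensions of $H$, namely the trivial one and $\overline H$.

For $n\ge1$ let $\UU_i'$ be the pullbacks of the tautological bundles under $\psi_n^{(p)}$. The isotropic part of $f_n$ is $\gamma\,\psi_n^{(p)}$, where
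\[
\gamma=u_n^{-1}\Lambda\,\bar u_{n-1}^{(p)}
\]
is an isomorphism onto the Lagrangian member of $o_n$. Our coordinates on $Y_n$ include the $p$th powers of those of $X_{n-1}$. So by \eqref{eq:factor}, the poles of $\gamma$ and $\gamma^{-1}$ are bounded by $O(1)h$.

In both cases there is a constant $C$ such that
\begin{equation}\label{eq:lattices}
\UU_i\subset\UU_i'(Ch),\qquad\UU_i'\subset\UU_i(Ch),
\end{equation}
and such that $\UU_i^\vee(Ch)$ and $(\UU_i')^\vee(Ch)$ are globally generated. Their determinants are dominated by $O(p)h$. These bundles are pulled back from Grassmannians, so
\begin{equation}\label{eq:chern}
h^a\cdot(\text{a monomial of weight $r-a$ in their Chern classes})=O(p^{r-a}\delta_n).
\end{equation}

We claim that corresponding Chern numbers of the $\UU_i$ and the $\UU_i'$ differ by $O(p^{r-1}\delta_n)$. By \eqref{eq:chern}, it is enough to compare monomials in the Segre classes of the twisted bundles. Such a monomial is an intersection number of base point free divisors $\zeta_j=\mathcal O(1)+Ch$ on a fibre product $Z$ of projective bundles of lines in the $\UU_i$. On a birational model of $Z$ we also have the corresponding divisors $\zeta_j'$. By \eqref{eq:lattices}, the classes $Ch\pm(\zeta_j-\zeta_j')$ are effective. Exchanging the factors one at a time, we change the intersection number by
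\[
O\Big(h\cdot\big(Ch+\textstyle\sum_j\zeta_j\big)^{\dim Z-1}\Big).
\]
Pushing forward to $\overline Y$ turns this into a combination of the numbers \eqref{eq:chern} with $a\ge1$, which proves the claim.

Frobenius multiplies Chern numbers of weight $r$ by $p^r$. This gives (2), and together with Lemma~\ref{lem:positive} it gives (1).
\end{proof}

\subsection{Conclusion of proof}
We prove the following two statements for $0\le n<m$. In each of them, the bound on $p$ may depend on $\sigma$, but $\varepsilon$ does not.
\begin{itemize}
\item[$(A_n)$] There is $\varepsilon>0$ such that $\langle f_n,\Omega\rangle_\sigma\ge\varepsilon p^{N_{n+1}}$ for every Schubert variety $\Omega\subset\Phi_n$ of codimension $r_n$, every fixed $\sigma\ne0$ and all large $p$.
\item[$(B_n)$] There is $\varepsilon>0$ such that $\#\{y\in Y_n(\sigma):f_n(y)\in V^\circ\}\ge\varepsilon p^{N_{n+1}}$ for every test set $V^\circ$ at level $n$, every fixed $\sigma\ne0$ and all large $p$.
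\end{itemize}
Statement $(A_0)$ is Lemma~\ref{lem:compare}(1).

Assume $(A_n)$. The class of $V$ is a non-zero sum of Schubert classes, so $\langle f_n,V\rangle_\sigma\ge\varepsilon p^{N_{n+1}}$. By \eqref{eq:degree} we have $p^{r_n}\delta_n=O(p^{N_{n+1}})$. Hence Lemma~\ref{lem:excess} gives at least $(\varepsilon/2C)p^{N_{n+1}}$ points of $Y_n(\sigma)$ which map to $V$, for every $\sigma$ and large $p$. In proving $(B_n)$ we may replace $\sigma$ by a multiple. So by Lemma~\ref{lem:stepanov} we may assume that at most $(\varepsilon/4C)p^{N_{n+1}}$ of these points map to $V\setminus V^\circ$. This proves $(B_n)$.

Assume $(B_n)$, with $n+1<m$. Let $\sigma'$ be a non-zero function on $X_{n+1}$, and let $Z$ be the complement of $X_{n+1}\cap\{\sigma'\ne0\}$ in $M\times O_{n+1}$. It has codimension greater than $c_{n+1}$ in $M\times\Fl_{n+1}$. Choose $\sigma$ vanishing outside the open subset of $M$ which Corollary~\ref{cor:dim} attaches to $Z$, and put
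\[
Y'=\{y\in Y_n(\sigma):f_n(y)\in O_{n+1}\}.
\]
We regard $Y'$ as a horizontal subvariety of $(M\times O_{n+1})_p$. Each of its components has dimension at least $r_{n+1}\ge1$, whereas $Y'\cap Z$ has dimension at most $r_{n+1}-1$. So a dense open subset of $Y'$ is an open subset of $Y_{n+1}(\sigma')$.

Let $\Omega\subset\Psi_{n+1}$ be a Schubert variety of codimension $r_{n+1}$. By $(B_n)$ and Lemma~\ref{lem:excess}, the preimage of $\Omega$ in $Y'$ under $j_{n+1}\circ f_n$ is finite, with at least $\varepsilon p^{N_{n+1}}$ points. Since $\Psi_{n+1}$ is homogeneous, each isolated point contributes at least $1$ to the intersection number, and the remaining contributions are non-negative \cite[\S12.2]{fulton}. Thus
\[
\langle\psi_{n+1},\Omega\rangle_{\sigma'}\ge\varepsilon p^{N_{n+1}}.
\]
By Lemma~\ref{lem:compare}(2) and \eqref{eq:degree},
\[
\langle f_{n+1},\Omega\rangle_{\sigma'}\ge\varepsilon p^{N_{n+2}}-O(p^{N_{n+2}-1}),
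\]
which proves $(A_{n+1})$.

We have now established $(B_{m-1})$. As $r_m=0$, the set $\Phi_{m-1}\cap O_m$ is a test set at level $m-1$. So for large $p$ some point of $Y_{m-1}$ maps to it, and the corresponding point of $M_p$ agrees with $\nu$ to order $m$. \qed

\section{Future directions}
\begin{enumerate}
\item Does Theorem~\ref{thm:curves} hold for every prime? By the example following Corollary~\ref{cor:hyper}, a proof would have to use more than the monodromy in characteristic $0$. Can one at least give an explicit bound on $p$ in terms of $g$?
\item Does a big family of dimension $d$ meet $S_\nu$ itself when $c(\nu)=d$ and $p$ is large? The points that we construct are isolated, so we cannot differentiate along them to check the remaining open conditions.
\item Does the analogue of Theorem~\ref{thm:main} hold for Newton strata? These are not determined by $A[p]$, so canonical flags do not suffice to describe them.
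\item Lemma~\ref{lem:stepanov} shows that a big family of dimension $d$ has, on a suitable open subset, at most $\varepsilon p^d$ fibres of certain types of codimension greater than $d$. Can one save a power of $p$?
\end{enumerate}

\end{document}
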